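\documentclass[11pt]{amsart}
\usepackage{geometry,amsmath,amssymb}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{assumption}{Assumption}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Nb}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\title[Spectral Gaps at Incommensurate Flux]{Opening and Persistence of Spectral Gaps of Square, Triangular, and Honeycomb Lattices at Incommensurate Magnetic Flux}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
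The gap labeling theorem lists the possible spectral gaps of a lattice electron in a magnetic field of irrational flux $\alpha$. The Dry Ten Martini Problem asks whether all of them are open for the almost Mathieu operator. We prove that they are, for every irrational $\alpha$ and every nonzero coupling, including the critical coupling of the Hofstadter model. We also determine exactly which gaps are open on the triangular and honeycomb lattices with arbitrary nearest neighbor hoppings. For graphene, the gap at filling $r+\kappa\alpha$ is closed precisely when the integers $r$ and $\kappa$ are both even. The proof derives a massive Dirac model for each gap at weak coupling by a momentum space truncation. It then shows that the maximum of the Lyapunov exponent over the gap cannot decrease as the coupling grows.
\end{abstract}

\section{Introduction}

An electron on a two-dimensional lattice in a constant magnetic field feels two periodicities, one from the lattice and one from the field. Its spectrum, plotted against the flux $\alpha$ per unit cell, is the Hofstadter butterfly \cite{Hof}. Moir\'e materials have unit cells large enough for this spectrum to be observed \cite{Dean}. What an experiment sees are the gaps, each of which carries a plateau of the Hall conductance.

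When $\alpha$ is irrational the two periodicities are incommensurate, and there is no band structure. The gaps are still constrained by topology: the number of states per site below a gap must be $r+\kappa\alpha$ with $r,\kappa\in\Z$, and $\kappa$ is the Hall conductance up to sign. Topology does not say which of these labels belong to actual gaps.

The best known case is the square lattice, which reduces to the almost Mathieu operator
\begin{equation}\label{amo}
(H_{\lambda,\alpha,\theta}\psi)_n=\psi_{n+1}+\psi_{n-1}+2\lambda\cos 2\pi(\theta+n\alpha)\,\psi_n .
\end{equation}
Kac asked whether all its gaps are there, a question that Simon \cite{Simon} made known and that is now called the Dry Ten Martini Problem. Avila, You, and Zhou \cite{AYZ} answered it for $\lambda\neq0,\pm1$. They left open the critical coupling $|\lambda|=1$, which is the isotropic lattice of Hofstadter's picture.

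This paper has three results. First, all gaps of \eqref{amo} are open for every irrational $\alpha$ and every $\lambda\ne0$, including $|\lambda|=1$. Second, we give a necessary and sufficient condition for a gap to be open on the triangular lattice with arbitrary complex hoppings. This is our main result, Theorem \ref{thm:main}, and it contains the first. Third, we classify the gaps of the honeycomb lattice. For graphene the analogue of Kac's question has a negative answer at every irrational flux: the gap at filling $r+\kappa\alpha$ is closed if $r$ and $\kappa$ are both even, and open otherwise.

Our first step resembles the method by which Quan, Watson, and Massatt \cite{QWM}, following \cite{MCLO}, construct continuum models of incommensurate bilayers. They unfold the Hamiltonian onto a lattice of momenta, keep the isolated clusters of momenta whose energies lie near a band crossing, remove the rest by Schur complements, and Taylor expand what remains. We apply similar steps to the crossing responsible for a given gap. The outcome is a Dirac model with an explicit mass, valid when the coupling is very small.

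We then prove that this mass decides the fate of the gap all the way to the critical coupling. In \cite{QWM} the lattice is divided into rings, and the coupling across rings is small. We divide the lattice into sectors, and find that the current carried by the Green's function from one sector to the next cancels exactly. As a consequence, the maximum of the Lyapunov exponent over a gap is monotone in the coupling, so a gap that has opened cannot close. When the mass vanishes, its winding number forces the gap to stay closed. No arithmetic condition on $\alpha$ is used.

We now place these results in the literature. Cantor spectrum for \eqref{amo} was proved in increasing generality in \cite{BS,CEY,Puig,AJ09}, and has recently been extended to large classes of analytic potentials \cite{GJY1,GJY2}. Before \cite{AYZ}, all gaps were shown to be open in various parameter ranges in \cite{CEY,Puig,AJ09,AJ10,LY}. Stability of this property in the supercritical regime is studied in \cite{LXZ}. At critical coupling, the results of \cite{CEY,AJ09} require $\alpha$ to be exponentially well approximated by rationals, and \cite{Kra} treats gaps near the center of the spectrum.

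The work closest to ours is that of Riedel \cite{Riedel}, which announces that all gaps of \eqref{amo} are open. Two ideas that we use are his. One is to study the pair of recurrences \eqref{cos}--\eqref{sin} for the resolvent. The other is that a closing gap would produce a critical point of the Lyapunov exponent in energy and coupling. The later literature has continued to treat the problem as open \cite{AYZ}, and we use no result of \cite{Riedel}. To our knowledge the sector identity of Lemma \ref{lem:sector} and the monotonicity it gives are new.

For the honeycomb lattice, Cantor spectrum is proved in \cite{BHJ}. The absence of even Hall plateaus near the Dirac energy is familiar in physics, and the gap labels have been studied at rational flux in \cite{HFA,AEG}. Band touching on the triangular lattice is studied in \cite{BKS}. For the extended Harper model, which contains the triangular lattice, Han \cite{Han} proved gap opening at Diophantine frequencies in the non-self-dual region. Corollary \ref{cor:tri} shows that in statements of this kind, parameters at which the hopping function has a real zero have to be set apart.

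\subsection{Structure of paper}
Section 2 defines the models and their momentum space form, and collects the known facts we need. Section 3 derives the Dirac model and the sector identity, and states the classification of gaps. Section 4 applies it to the three lattices. The appendices contain the proofs of the three lemmas and of the main theorem.

\section{Tight-Binding Model}

\subsection{Magnetic translations}
Write $e(x):=e^{2\pi ix}$, and $m\wedge n:=m_1n_2-m_2n_1$ for $m,n\in\Z^2$. The magnetic translations on $\ell^2(\Z^2)$ are
\[
(W_m\psi)(n):=e^{\pi i\alpha\, m\wedge n}\psi(n-m).
\]
They are unitary and satisfy $W_m^*=W_{-m}$ and $W_mW_n=e^{\pi i\alpha\, m\wedge n}W_{m+n}$. We set $U:=W_{(1,0)}$ and $V:=W_{(0,1)}$, so that $UV=e(\alpha)VU$.

\begin{assumption}\label{as:irr}
The flux $\alpha$ is irrational.
\end{assumption}

The $C^*$-algebra $\A$ generated by $U$ and $V$ is then the irrational rotation algebra. It is simple, and $\tau(A):=\langle\delta_0,A\delta_0\rangle$ is its unique tracial state, which is faithful. For $y\in\R^2$ and $R\in SL(2,\Z)$, the map
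\begin{equation}\label{aut}
W_n\mapsto e(y\cdot n)W_{Rn}
\end{equation}
extends to an automorphism of $\A$ preserving $\tau$. The automorphisms with $R=I$ are called gauge transformations. They are generated by the derivations $\partial_jW_n:=2\pi in_jW_n$, and $\tau\circ\partial_j=0$. We need the following form of gap labeling.

\begin{theorem}[\cite{PV,Rieffel,Connes}]\label{thm:label}
Every projection $P\in\A$ has $\tau(P)=r+\kappa\alpha$ for some $r,\kappa\in\Z$. If $P$ is smooth under gauge transformations, then $\tau(P[\partial_1P,\partial_2P])=\pm2\pi i\kappa$.
\end{theorem}

\subsection{Triangular lattice model}
Let $b_1:=(1,0)$, $b_2:=(0,1)$, and $b_3:=(-1,-1)$. The vectors $\pm b_i$ are the bonds of a triangular lattice. For $t_1,t_2,t_3\in\C$ we define
\begin{equation}\label{H}
H:=\sum_{i=1}^3\big(t_iW_{b_i}+\bar t_iW_{-b_i}\big).
\end{equation}
The square lattice is the case $t_3=0$. The honeycomb lattice is reduced to \eqref{H} in Section 4.

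\begin{assumption}\label{as:two}
At least two of $t_1,t_2,t_3$ are nonzero.
\end{assumption}

A matrix in $SL(2,\Z)$ permutes $b_1,b_2,b_3$ cyclically, and gauge transformations multiply the $t_i$ by arbitrary phases whose product is $1$. After applying \eqref{aut} and dividing by a positive constant, we can therefore arrange that
\begin{equation}\label{normal}
t_1=1,\qquad |t_2|\le1,\qquad |t_3|\le1 .
\end{equation}
This changes neither the ratios of the moduli $|t_i|$ nor the argument of $t_1t_2t_3$. Under \eqref{normal} we introduce a coupling constant $s\in(0,1]$ by
\begin{equation}\label{Hs}
H_s:=U+U^*+sT,\qquad T:=\sum_{i=2,3}\big(t_iW_{b_i}+\bar t_iW_{-b_i}\big).
\end{equation}
Thus $H_1=H$, and $H_s$ describes weakly coupled chains when $s$ is small.

\subsection{Momentum space}
For each momentum $\theta\in\R/\Z$, the formula
\[
W_{(p,q)}\delta_n=e\big(p(\theta+n\alpha+q\alpha/2)\big)\,\delta_{n+q}
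\]
defines a representation $A\mapsto A(\theta)$ of $\A$ on $\ell^2(\Z)$. The site $n$ carries the momentum $\theta+n\alpha$. Since $\A$ is simple, $A(\theta)$ has the same spectrum as $A$. Moreover $\tau(A)=\int_0^1A(\theta)_{00}\,d\theta$. The operator $H(\theta)$ is the Jacobi matrix with entries
\begin{equation}\label{jacobi}
H(\theta)_{nn}=d(\theta+n\alpha),\qquad H(\theta)_{n+1,n}=h\big(\theta+(n+\tfrac12)\alpha\big),
\end{equation}
where
\[
d(y):=2\re\big(t_1e(y)\big),\qquad h(y):=t_2+\bar t_3\,e(y).
\]

\subsection{Density of states and Lyapunov exponent}
The integrated density of states of a self-adjoint $X\in\A$ is $N_X(E):=\tau(1_{(-\infty,E]}(X))$. Because $\tau$ is faithful, the support of $dN_X$ is the spectrum $\sigma(X)$.

\begin{definition}
A \emph{label} is a number $\nu=r+\kappa\alpha\in(0,1)$ with $r,\kappa\in\Z$. The gap of $X$ with label $\nu$ is the set of real $E\notin\sigma(X)$ with $N_X(E)=\nu$. We call it \emph{open} if it is nonempty, and \emph{closed} otherwise.
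\end{definition}

An open gap is a bounded component of $\R\setminus\sigma(X)$, and by Theorem \ref{thm:label} every such component has a label. The spectral projection below an open gap is a Riesz integral of the resolvent, so it depends smoothly on $X$. Nearby projections are unitarily equivalent. Hence $N_X(E)$ is locally constant on the open set of pairs $(X,E)$ with $E\notin\sigma(X)$. In particular, an open gap stays open under small perturbations of $X$.

For the Hamiltonian \eqref{H} we define
\[
L(E):=\int\log|E-E'|\,dN_H(E').
\]
By the Thouless formula this is the Lyapunov exponent, up to an additive constant that depends on how the transfer matrices are normalized.

\begin{lemma}\label{lem:floor}
Let Assumptions \ref{as:irr} and \ref{as:two} hold. Then $L(E)\ge\log\max_i|t_i|$ for all $E\in\R$, with equality for all $E\in\sigma(H)$.
\end{lemma}

This is due to Bourgain and Jitomirskaya \cite{BJ} for the square lattice, and the extended Harper model is treated in \cite{JM}. Since we allow complex hoppings, we repeat their argument in Appendix \ref{app:floor}.

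\section{Derivation of spectral gaps from continuum Dirac models}

Throughout this section we assume \eqref{normal}, except in the statement of Theorem \ref{thm:main}. We fix a label $\nu=r+\kappa\alpha$ and write $k:=|\kappa|\ge1$.

\subsection{Truncation and Taylor expansion}
The decoupled chains have dispersion $d(y)=2\cos2\pi y$. At filling $\nu$ their Fermi points are $\pm\theta_0$ and their Fermi energy is $E_0$, where
\[
\theta_0:=\sgn(\kappa)\frac{1-\nu}{2},\qquad E_0:=d(\theta_0).
\]
The sign is chosen so that $\theta_0+k\alpha=-\theta_0$ modulo $1$. The two Fermi points are therefore $k$ sites apart in momentum space. By Assumption \ref{as:irr}, $d(\theta_0+n\alpha)=E_0$ only for $n=0$ and $n=k$. The amplitude of the shortest path between these two sites is
\begin{equation}\label{gamma}
\gamma(t_2,t_3):=\frac{\prod_{n=0}^{k-1}h\big(\theta_0+(n+\frac12)\alpha\big)}{\prod_{n=1}^{k-1}\big(E_0-d(\theta_0+n\alpha)\big)} .
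\end{equation}
Since $e(\theta_0)=-(-1)^re^{-\pi ik\alpha}$, the factors in the numerator are
\begin{equation}\label{factors}
h\big(\theta_0+(n+\tfrac12)\alpha\big)=t_2-(-1)^r\,\bar t_3\,e^{\pi i\alpha(2n+1-k)} .
\end{equation}

It will be useful to allow a direct hopping between the Fermi points as well. For $\eps>0$ and $\xi=(a,z,t_2,t_3)\in[0,1]\times\C^3$, let
\begin{equation}\label{X}
X_{\eps,\xi}:=U+U^*+\eps aT+\eps^k\big(zV^k+\bar zV^{-k}\big),\qquad \mu(\xi):=a^k\gamma(t_2,t_3)+z .
\end{equation}
Then $X_{\eps,\xi}=H_\eps$ when $a=1$ and $z=0$. Truncating to the momenta near $\pm\theta_0$ and expanding about the crossing gives, to leading order and after an $O(\eps^2)$ shift of energy and momentum, the Dirac symbol
\[
\begin{pmatrix} d'(\theta_0)(y-\theta_0)&\eps^k\bar\mu\\ \eps^k\mu&-d'(\theta_0)(y-\theta_0)\end{pmatrix}.
\]
The next lemma says that a nonzero mass $\mu$ opens the gap. Perturbative gap opening of this kind is classical. The form below, uniform in the parameters and valid for every irrational $\alpha$, is the one we need.

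\begin{lemma}\label{lem:dirac}
Let Assumption \ref{as:irr} hold, and let $\K\subset[0,1]\times\C^3$ be a compact set on which $\mu$ does not vanish. Then there is $\eps_0>0$ such that the gap of $X_{\eps,\xi}$ with label $\nu$ is open for all $0<\eps\le\eps_0$ and $\xi\in\K$.
\end{lemma}
\begin{proof}
The proof is given in Appendix \ref{app:dirac}.
\end{proof}

\subsection{Sector decomposition}
The threshold $\eps_0$ depends on $k$ and $\alpha$ and may be extremely small. To go beyond it we return to the lattice $\Z^2$. For $E\in\C\setminus\sigma(H_s)$, let
\[
G:=(E-H_s)^{-1},\qquad c_n:=\langle\delta_n,G\delta_0\rangle=\tau(W_{-n}G).
\]
The lattice lines through the origin in the directions $b_2$ and $b_3$ bound the double sector $\{x_1(x_2-x_1)>0\}$. We define the weight
\[
\chi(x):=\tfrac12\Big(1+\sgn\big(x_1(x_2-x_1)\big)\Big),\qquad x\in\R^2,
\]
with $\sgn0=0$. It equals $1$ inside the double sector, $\frac12$ on its boundary, and $0$ outside.

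\begin{lemma}\label{lem:sector}
Let Assumption \ref{as:irr} hold. For every $E\in\C\setminus\sigma(H_s)$,
\begin{equation}\label{sector}
s\,\im\Big(\tau(TG)\,\overline{\tau(G)}\Big)=-2\,(\im E)\sum_{n\ne0}\chi(n)|c_n|^2 .
\end{equation}
If in addition $E$ is real and $\tau(G)=0$, then
\begin{equation}\label{mono}
-s\,\tau(TG)=\frac{2\sum_{n}\chi(n)|c_n|^2}{\sum_n|c_n|^2}\ge0 .
\end{equation}
\end{lemma}
\begin{proof}
The proof is given in Appendix \ref{app:sector}.
\end{proof}

Let $L(E,s)$ denote the function $L$ for $H_s$. In a gap we have $\partial_EL=\tau(G)$ and $\partial_sL=-\tau(TG)$. So \eqref{mono} says that $\partial_sL\ge0$ at the energy where $L$ is largest.

\subsection{Classification of the gaps}
We can now state the main result.

\begin{theorem}\label{thm:main}
Let Assumptions \ref{as:irr} and \ref{as:two} hold, and let $\nu=r+\kappa\alpha\in(0,1)$ with $r,\kappa\in\Z$. The gap of the Hamiltonian \eqref{H} with label $\nu$ is closed if and only if both of the following hold:
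\begin{enumerate}
\item[(i)] the two smallest of the numbers $|t_1|,|t_2|,|t_3|$ are equal;
\item[(ii)] $t_1t_2t_3=(-1)^re^{\pi i\alpha j}\,|t_1t_2t_3|$ for some $j\in\{1-|\kappa|,\,3-|\kappa|,\dots,|\kappa|-1\}$.
\end{enumerate}
If the gap is open and \eqref{normal} holds, then the gap of $H_s$ with label $\nu$ is open for every $s\in(0,1]$, and the maximum of $L(\cdot,s)$ over it is a positive nondecreasing function of $s$.
\end{theorem}
\begin{proof}
The proof is given in Appendix \ref{app:main}.
\end{proof}

By \eqref{factors}, conditions (i) and (ii) together say that $\gamma=0$. In other words, a gap of the tight-binding model is open exactly when its leading order continuum model is massive. The theorem gives no explicit lower bound on the width of the gap.

\section{Applications to Three Lattices}

\subsection{Square lattice}
\begin{corollary}[Dry Ten Martini Problem]\label{cor:amo}
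For every irrational $\alpha$ and every real $\lambda\neq0$, including $\lambda=\pm1$, each number in $(\Z+\alpha\Z)\cap(0,1)$ is the value of the integrated density of states on an open spectral gap of the almost Mathieu operator \eqref{amo}.
\end{corollary}
\begin{proof}
By \eqref{jacobi}, the operator \eqref{amo} is $H(\theta)$ with $(t_1,t_2,t_3)=(\lambda,1,0)$. The two smallest moduli are $0$ and $\min(|\lambda|,1)$, so condition (i) fails.
\end{proof}

\subsection{Triangular lattice}
Positive hoppings describe a uniform field, with the same flux through every triangle.

\begin{corollary}\label{cor:tri}
Let $\alpha$ be irrational and $t_1,t_2,t_3>0$. The gap with label $r+\kappa\alpha$ is closed if and only if the two smallest hoppings are equal, $r$ is even, and $\kappa$ is odd.
\end{corollary}
\begin{proof}
Condition (ii) reads $(-1)^re^{\pi i\alpha j}=1$, which means that $j=0$ and $r$ is even. The value $j=0$ is allowed exactly when $\kappa$ is odd.
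\end{proof}

\subsection{Honeycomb lattice}
The nearest neighbor Hamiltonian with hoppings $\rho_1,\rho_2,\rho_3>0$ and flux $\alpha$ per hexagon is
\[
H_{\rm hc}:=\begin{pmatrix}0&D^*\\D&0\end{pmatrix},\qquad D:=\rho_1+\rho_2U+\rho_3V^* .
\]
Graphene corresponds to $\rho_1=\rho_2=\rho_3$. The filling per hexagon, measured from charge neutrality, is
\[
f(E):=(\tau\otimes\tr)\big(1_{(-\infty,E]}(H_{\rm hc})\big)-1\in[-1,1].
\]

\begin{corollary}\label{cor:hc}
Let $\alpha$ be irrational and $r+\kappa\alpha\in(-1,1)$ with $r,\kappa\in\Z$. The gap of $H_{\rm hc}$ at filling $r+\kappa\alpha$ is closed if and only if the two largest of $\rho_1,\rho_2,\rho_3$ are equal and both $r$ and $\kappa$ are even.
\end{corollary}
\begin{proof}
The operators $D^*D$ and $DD^*$ have the same moments, hence the same density of states and the same spectrum. The spectrum of $H_{\rm hc}$ and its density of states are symmetric about $0$. It follows that a real $E$ lies outside $\sigma(H_{\rm hc})$ exactly when $E^2\notin\sigma(D^*D)$, and then $f(E)=\sgn(E)N_{D^*D}(E^2)$.

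Suppose first that the filling is nonzero. By symmetry we may take it positive. Since $U^*V^*=e^{\pi i\alpha}W_{b_3}$, the operator $D^*D-\sum_i\rho_i^2$ has the form \eqref{H} with
\[
t_1=\rho_1\rho_2,\qquad t_2=\rho_1\rho_3,\qquad t_3=e^{\pi i\alpha}\rho_2\rho_3 .
\]
Condition (i) says that the two largest $\rho_i$ are equal. Condition (ii) says that $j=1$ and $r$ is even. The value $j=1$ is allowed exactly when $\kappa$ is even.

The gap at filling zero is open exactly when $D$ is invertible. After multiplying $D$ by a unitary, we can write it as $\rho+Y$, where $\rho$ is the largest hopping and $Y=\rho'W+\rho''W'$. Here $W$ and $W'$ are magnetic translations along a basis of $\Z^2$, up to phases. By the commutation relation and unique ergodicity, the spectral radius of $Y$ is
\[
\lim_{n\to\infty}\ \sup_x\prod_{j=1}^n|\rho'+\rho''e(x+j\alpha)|^{1/n}=\exp\int_0^1\log|\rho'+\rho''e(x)|\,dx=\max(\rho',\rho'').
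\]
Gauge transformations show that $\sigma(Y)$ is invariant under rotations. So $D$ is invertible if and only if $\rho>\max(\rho',\rho'')$.
\end{proof}

For graphene at small flux $\alpha>0$, the closed gaps include those at fillings $0,\pm2\alpha,\pm4\alpha,\dots$. These are the gaps that would separate the two valleys within a Landau level. By Corollary \ref{cor:hc}, coupling between the valleys never opens them at irrational flux, not even by an exponentially small amount.

\appendix

\section{Proof of Lemma \ref{lem:floor}}\label{app:floor}

Let $t:=\max_i|t_i|$. By a cyclic permutation we may assume $|t_2|=t$. Define
\[
A_E(\theta):=\begin{pmatrix}E-d(\theta)&-|h(\theta-\alpha/2)|^2\\1&0\end{pmatrix},\qquad A_E^{(n)}(\theta):=A_E(\theta+(n-1)\alpha)\cdots A_E(\theta),
\]
and, for any real $\alpha$,
\[
\Lambda(\alpha,E):=\lim_{n\to\infty}\frac1n\int_0^1\log\|A_E^{(n)}(\theta)\|\,d\theta .
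\]
The entries of $A_E$ are trigonometric polynomials in $\theta$, with coefficients continuous in $(\alpha,E)$. By \cite[Theorem 1.5]{AJS}, the Lyapunov exponents of an analytic matrix cocycle over a circle rotation, invertible or not, are jointly continuous in the frequency and the cocycle at every irrational frequency. Hence $\Lambda$ is continuous at $(\alpha,E)$ when $\alpha$ is irrational.

\medskip\noindent\textbf{Thouless formula.}
The upper left entry of $A_E^{(n)}(\theta)$ is the determinant of $E-H(\theta)$ restricted to $[0,n-1]$. The other entries are such determinants on slightly shorter intervals, multiplied by bounded factors. For irrational $\alpha$, the normalized eigenvalue counting measures of these restrictions converge weakly to $dN_H$, uniformly in $\theta$. This gives $\Lambda(\alpha,E)=L(E)$ for $E\notin\R$. Both sides are subharmonic on $\C$, so they agree everywhere.

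\medskip\noindent\textbf{Lower bound.}
A $2\times2$ matrix satisfies $\|A\|^2\ge|\det A|$. Hence, by Jensen's formula,
\[
L(E)\ge\int_0^1\log|h(y)|\,dy=\log\max(|t_2|,|t_3|)=\log t .
\]

\medskip\noindent\textbf{Upper bound.}
Let $E\in\sigma(H)$, and take reduced fractions $p/q\to\alpha$. The Jacobi matrices \eqref{jacobi} with frequency $p/q$ and $\theta=0$ converge strongly to $H(0)$. So there are points $E_q$ in their spectra with $E_q\to E$.

Fix $q\ge2$, take frequency $p/q$, and let $\Delta(\theta):=\tr A_{E_q}^{(q)}(\theta)$. By cyclicity of the trace, $\Delta$ is $1/q$-periodic. It is the sum of $\prod_n(E_q-d(\theta+np/q))$ and terms of degree at most $q-1$ in $e(\pm\theta)$, because each factor $|h|^2$ takes the place of two factors $E_q-d$. Therefore
\[
\Delta(\theta)=\Delta_0+\zeta e(q\theta)+\bar\zeta e(-q\theta),\qquad |\zeta|=|t_1|^q\le t^q .
\]
For every $y$ we also have
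\[
\prod_{n=0}^{q-1}|h(y+np/q)|=\big|t_2^q-(-\bar t_3e(y))^q\big|\le2t^q .
\]
On the spectrum of a periodic Jacobi matrix, the modulus of the discriminant is at most twice the product of the moduli of the hoppings over a period. This remains true when a hopping vanishes. So $|\Delta(0)|\le4t^q$, and then $|\Delta(\theta)|\le8t^q$ for all $\theta$. Since $|\det A_{E_q}^{(q)}|\le4t^{2q}$, the spectral radius of $A_{E_q}^{(q)}(\theta)$ is at most $10t^q$. Thus
\[
\Lambda(p/q,E_q)\le\log t+q^{-1}\log10 .
\]
Continuity of $\Lambda$ gives $L(E)\le\log t$. \qed

\section{Proof of Lemma \ref{lem:dirac}}\label{app:dirac}

Constants in this appendix may depend on $\alpha$, $\nu$, and $\K$, but not on $\eps$ or $\xi\in\K$.

\medskip\noindent\textbf{Resonant momenta.}
Set
\[
g(y,E):=a^k\,\frac{\prod_{n=0}^{k-1}h\big(y+(n+\frac12)\alpha\big)}{\prod_{n=1}^{k-1}\big(E-d(y+n\alpha)\big)}+z ,
\]
so that $g(\theta_0,E_0)=\mu$. Choose a closed arc $J$ centered at $\theta_0$, so short that:
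\begin{itemize}
\item the arcs $J+n\alpha$ with $|n|\le3k$ are pairwise disjoint;
\item $d'$ has no zero on $J$;
\item $|g(y,E_0)|\ge c>0$ for $y\in J$ and $\xi\in\K$.
\end{itemize}
This is possible because $\alpha$ is irrational, $0<|\theta_0|<\frac12$, and $\mu\neq0$ on $\K$. Note that $J+k\alpha=-J$. Outside $J\cup(-J)$ we have $|d-E_0|\ge2c_0$ for some $c_0>0$.

Fix $\theta$, and call the site $n$ resonant if $\theta+n\alpha\in J\cup(-J)$. The resonant sites form pairs $\{n,n+k\}$ with $\theta+n\alpha\in J$. Sites in different pairs are more than $2k$ apart. Let $\Pi$ be the projection onto the resonant sites.

\medskip\noindent\textbf{Schur complement.}
Write $X_{\eps,\xi}(\theta)=d+Y$, where $d$ is the diagonal part and
\[
Y=\eps aT+\eps^kZ,\qquad Z:=zV^k+\bar zV^{-k}.
\]
Let $E$ be real with $|E-E_0|\le c_0$, and set $R:=(E-d)^{-1}(1-\Pi)$, so that $\|R\|\le c_0^{-1}$. For small $\eps$, the restriction of $X_{\eps,\xi}(\theta)-E$ to the nonresonant sites is invertible. The whole operator is then invertible if and only if the Schur complement
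\[
F=\Pi(d-E)\Pi+\sum_{j\ge0}\Pi Y(RY)^j\Pi
\]
is invertible on the range of $\Pi$. Collecting the terms of order at most $k$ in $\eps$ gives $F=F_0+O(\eps^{k+1})$ in operator norm, where
\[
F_0:=\Pi(d-E)\Pi+\sum_{j=1}^k(\eps a)^j\,\Pi T(RT)^{j-1}\Pi+\eps^k\Pi Z\Pi .
\]
The operator $F_0$ has hopping range at most $k$, so it does not couple different pairs. On the pair $\{n,n+k\}$, with $y=\theta+n\alpha\in J$, it is the matrix
\[
B(y,E)=\begin{pmatrix}\beta_1(y,E)&\eps^k\,\overline{g(y,E)}\\ \eps^kg(y,E)&\beta_2(y,E)\end{pmatrix}.
\]
The off-diagonal entry comes from $Z$ and from the unique path of length $k$ joining the two sites. The diagonal corrections come from closed paths of length between $2$ and $k$. These paths stay within distance $k/2$ of their starting site, so they meet no other resonant site. Hence $\beta_1$ and $\beta_2$ are real and smooth in $(y,E,\eps,\xi)$, and
\[
\beta_1=d(y)-E+O(\eps^2),\qquad \beta_2=d(y+k\alpha)-E+O(\eps^2),
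\]
with the same bounds on the derivatives of the errors in $(y,E)$.

\medskip\noindent\textbf{Expansion at the crossing.}
At $\eps=0$, the equations $\beta_1=\beta_2=0$ are solved by $(\theta_0,E_0)$. The Jacobian there has rows $(d'(\theta_0),-1)$ and $(-d'(\theta_0),-1)$, so it is invertible. The implicit function theorem gives a solution $(y_\eps,E_\eps)=(\theta_0,E_0)+O(\eps^2)$ that is continuous in $\eps$.

Take $E=E_\eps$. On $J$, the derivatives $\partial_y\beta_1$ and $\partial_y\beta_2$ are bounded away from zero and have opposite signs. Therefore
\[
\beta_1\beta_2\le-c|y-y_\eps|^2,\qquad |\beta_1|+|\beta_2|\le C|y-y_\eps| .
\]
Also $|g(y,E_\eps)|$ is bounded below on $J$ for small $\eps$. It follows that
\[
|\det B|\ge c\big(|y-y_\eps|^2+\eps^{2k}\big),\qquad \|B\|\le C\big(|y-y_\eps|+\eps^k\big),
\]
and so $\|B^{-1}\|=\|B\|/|\det B|\le C\eps^{-k}$. Thus $\|F_0^{-1}\|\le C\eps^{-k}$, which makes $F$ invertible for $0<\eps\le\eps_0$. We conclude that $E_\eps\notin\sigma(X_{\eps,\xi})$.

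\medskip\noindent\textbf{The label.}
The number $N_{X_{\eps,\xi}}(E_\eps)$ is locally constant in $\eps\in(0,\eps_0]$, hence constant. As $\eps\to0$, the measures $dN_{X_{\eps,\xi}}$ converge weakly to $dN_{U+U^*}$, which has no atoms. The constant is therefore
\[
N_{U+U^*}(E_0)=|\{y\in\R/\Z:d(y)\le E_0\}|=1-2|\theta_0|=\nu . \qed
\]

\section{Proof of Lemma \ref{lem:sector}}\label{app:sector}

Let $\Nb:=\{\pm b_1,\pm b_2,\pm b_3\}$, and write $H_s=\sum_{m\in\Nb}u_mW_m$, where $u_{-m}=\bar u_m$. Since $c=G\delta_0\in\ell^2(\Z^2)$, all sums below converge absolutely.

\medskip\noindent\textbf{Two recurrences.}
The multiplication rule and cyclicity of $\tau$ give
\[
\tau(W_{-n}W_mG)=e^{\pi i\alpha\,m\wedge n}c_{n-m},\qquad \tau(W_{-n}GW_m)=e^{-\pi i\alpha\,m\wedge n}c_{n-m}.
\]
We apply $\tau(W_{-n}\,\cdot\,)$ to the identities $H_sG=EG-1$ and $GH_s=EG-1$, and take the half sum and the difference. For all $n\in\Z^2$ this yields
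\begin{align}
\sum_{m\in\Nb}u_m\cos(\pi\alpha\,m\wedge n)\,c_{n-m}&=Ec_n-\delta_{n,0},\label{cos}\\
\sum_{m\in\Nb}u_m\sin(\pi\alpha\,m\wedge n)\,c_{n-m}&=0.\label{sin}
\end{align}

\medskip\noindent\textbf{Decoupling of the sectors.}
We give each bond the weight of its midpoint, and claim that
\begin{equation}\label{decouple}
\sum_{m\in\Nb}\chi(n-m/2)\,u_m\cos(\pi\alpha\,m\wedge n)\,c_{n-m}=\chi(n)Ec_n\qquad\text{for all }n\ne0 .
\end{equation}
The linear forms $x_1=x\wedge(0,1)$ and $x_2-x_1=-x\wedge(1,1)$ are integers on $\Z^2$, and take values in $\{0,\pm1\}$ on $\Nb$. If one of them is nonzero at $n$, it therefore has the same sign at $n-m/2$. So if both are nonzero at $n$, then $\chi(n-m/2)=\chi(n)$, and \eqref{decouple} follows from \eqref{cos}.

Otherwise $n=jw$, where $w\in\{(0,1),(1,1)\}$ and $j$ is a nonzero integer. Exactly one of the forms vanishes at $n$, and
\[
\chi(n-m/2)=\chi(n)\pm\tfrac12\,m\wedge w ,
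\]
with a sign that does not depend on $m$. Since $m\wedge w\in\{0,\pm1\}$, we have
\[
\sin(\pi\alpha\,m\wedge n)=(m\wedge w)\sin(\pi\alpha j),\qquad (m\wedge w)\cos(\pi\alpha\,m\wedge n)=(m\wedge w)\cos(\pi\alpha j).
\]
By \eqref{cos}, the difference between the two sides of \eqref{decouple} is
\[
\pm\tfrac12\cos(\pi\alpha j)\sum_{m\in\Nb}(m\wedge w)\,u_mc_{n-m}.
\]
The last sum vanishes by \eqref{sin}, because $\sin(\pi\alpha j)\neq0$. This proves \eqref{decouple}.

\medskip\noindent\textbf{Summation.}
Consider
\[
Q:=\sum_{n\in\Z^2}\sum_{m\in\Nb}\chi(n-m/2)\,u_m\cos(\pi\alpha\,m\wedge n)\,\bar c_n\,c_{n-m}.
\]
The substitution $(n,m)\mapsto(n-m,-m)$ preserves the midpoint and the cosine, and it conjugates the remaining factors. Hence $Q$ is real.

We evaluate the terms with $n\ne0$ by \eqref{decouple}. For $n=0$, note that $\chi(-m/2)$ is $0$ when $m=\pm b_1$ and $\frac12$ for the other four vectors, and that $c_{-m}=\tau(W_mG)$. Therefore
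\[
Q=E\sum_{n\ne0}\chi(n)|c_n|^2+\frac s2\,\overline{\tau(G)}\,\tau(TG).
\]
Taking imaginary parts gives \eqref{sector}.

Finally, let $E\notin\sigma(H_s)$ be real with $\tau(G(E))=0$. Then $\tau(TG(E))$ is real, and
\[
\overline{\tau(G(E+i\eta))}=i\eta\,\tau(G(E)^2)+O(\eta^2).
\]
We apply \eqref{sector} at $E+i\eta$, divide by $\eta$, and let $\eta\to0$. Since $c_0=0$ and $\tau(G^2)=\sum_n|c_n|^2>0$ at $E$, the result is \eqref{mono}. \qed

\section{Proof of Theorem \ref{thm:main}}\label{app:main}

Conditions (i) and (ii) are unchanged by the reductions of Section 2.2, so we assume \eqref{normal}. By \eqref{factors}, they hold together if and only if $\gamma(t_2,t_3)=0$.

\medskip\noindent\textbf{Case 1, $\gamma\ne0$.}
Let $S$ be the set of $s\in(0,1]$ for which the gap of $H_s$ with label $\nu$ is open. It is relatively open. By Lemma \ref{lem:dirac} with $a=1$ and $z=0$, it contains an interval $(0,s_0]$. The largest hopping of $H_s$ has modulus $1$ for every $s\le1$, so Lemma \ref{lem:floor} gives
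\begin{equation}\label{floor}
L(\cdot,s)\ge0\ \text{ on }\R,\qquad L(\cdot,s)=0\ \text{ on }\sigma(H_s).
\end{equation}
The function $L$ is jointly upper semicontinuous in $(E,s)$, since it is the infimum over $\eta>0$ of the continuous functions $\frac12\tau\big(\log((E-H_s)^2+\eta)\big)$. On the open set where $E\notin\sigma(H_s)$ it is smooth, with
\[
\partial_EL=\tau(G),\qquad \partial_E^2L=-\tau(G^2)<0,\qquad \partial_sL=-\tau(TG).
\]

Let $s\in S$. On the gap, $L(\cdot,s)$ is strictly concave and nonnegative, hence positive. It vanishes at both endpoints, by \eqref{floor}. So it attains its maximum $M(s)>0$ at a unique interior point $E_*(s)$, where $\tau(G)=0$. By the implicit function theorem, $E_*$ is smooth on $S$. Then \eqref{mono} gives
\begin{equation}\label{Mprime}
M'(s)=\partial_sL(E_*(s),s)=-\tau(TG)\ge0,\qquad s\in S .
\end{equation}

Suppose that $S\ne(0,1]$, and let $s_1>s_0$ be the smallest point of $(0,1]\setminus S$. By \eqref{Mprime}, $M\ge M(s_0)$ on $[s_0,s_1)$. Choose $s^{(j)}\uparrow s_1$ such that $E_*(s^{(j)})$ converges to some $E_1$. Upper semicontinuity gives
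\[
L(E_1,s_1)\ge M(s_0)>0 .
\]
By \eqref{floor}, $E_1\notin\sigma(H_{s_1})$. The integrated density of states is constant near $(E_1,s_1)$, and it equals $\nu$ at the points $(E_*(s^{(j)}),s^{(j)})$. Hence $s_1\in S$, which is a contradiction. Thus $S=(0,1]$, and $M$ is positive and nondecreasing on it.

\medskip\noindent\textbf{Case 2, $\gamma=0$.}
Now $0<|t_2|=|t_3|\le1$, and we must show that the gap is closed. It suffices to treat $|t_2|<1$. Indeed, if the gap were open with $|t_2|=1$, it would be open for $H_s$ with $s$ slightly less than $1$, and $\gamma(st_2,st_3)=s^k\gamma(t_2,t_3)=0$.

We use the charge pumped around a loop of Hamiltonians, as introduced by Thouless \cite{Thouless}. Consider a smooth loop, parametrized by $u\in\R/\Z$, of self-adjoint Laurent polynomials in $U$ and $V$ of bounded degree, each having an open gap with label $\nu$. The spectral projections $P_u$ below this gap are smooth in $u$ and under gauge transformations. Define
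\[
I:=\int_0^1\tau\big(P_u[\partial_uP_u,\partial_1P_u]\big)\,du .
\]
This number is invariant under smooth homotopies of such loops. To see this, let $v$ be the homotopy parameter. Expanding the derivatives and using $\tau\circ\partial_1=0$, we find that
\[
\partial_v\,\tau\big(P[\partial_uP,\partial_1P]\big)-\partial_u\,\tau\big(P[\partial_vP,\partial_1P]\big)
\]
is a signed sum of traces of products of three first derivatives of $P$. Every first derivative of a projection is off-diagonal with respect to that projection. So is a product of three of them, which therefore has trace zero. Integration over $u$ gives $\partial_vI=0$.

Suppose that the gap of $H$ is open. By \eqref{factors} and Assumption \ref{as:irr}, the polynomial $\gamma(\cdot,t_3)$ has a simple zero at $t_2$. Choose $\eta>0$ so small that on the disk $|t_2'-t_2|\le\eta$ the gap stays open, $|t_2'|<1$, and $\gamma(\cdot,t_3)$ has no other zero. Consider the loop of Hamiltonians with hoppings $(1,t_2(u),t_3)$, where $t_2(u):=t_2+\eta e(u)$. It can be contracted within the disk, so $I=0$.

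On the other hand, $\gamma_u:=\gamma(t_2(u),t_3)$ is nonzero and winds once around the origin. We deform the loop in three steps.
\begin{enumerate}
\item Decrease the coupling $s$ from $1$ to a small number $\eps$. The gap stays open by Case 1. We arrive at the operators \eqref{X} with $a=1$ and $z=0$.
\item Decrease $a$ from $1$ to $0$, with $z=(1-a^k)\gamma_u$. Throughout this step $\mu=\gamma_u\ne0$.
\item With $a=0$, deform the loop $z=\gamma_u$ smoothly to $z=e(u)$ within $\C\setminus\{0\}$. Here $\mu=z\neq0$.
\end{enumerate}
The parameters $\xi$ used in steps (2) and (3) form a compact set that does not depend on $\eps$. By Lemma \ref{lem:dirac}, the gap stays open in these steps if $\eps$ is small enough. The final loop is
\[
U+U^*+\eps^k\big(e(u)V^k+e(-u)V^{-k}\big).
\]
It is obtained from its value at $u=0$ by the gauge transformation $V\mapsto e(u/k)V$. Hence $\partial_uP_u=k^{-1}\partial_2P_u$, and Theorem \ref{thm:label} gives
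\[
I=\frac1k\,\tau\big(P_0[\partial_2P_0,\partial_1P_0]\big)=\pm2\pi i\ne0 .
\]
This contradicts $I=0$, so the gap is closed. \qed

\end{document}
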